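# 𝒵-stability of crossed products by amenable groups: small boundaries and zero mean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elliott and Niu proved that the crossed product of a minimal homeomorphism is 𝒵-stable if the homeomorphism has mean dimension zero or, equivalently, the small boundary property. We prove the small boundary version for free minimal actions of every countably infinite amenable group. We prove the mean dimension version for a class of amenable groups that contains all infinite virtually solvable groups, all weakly branch groups, and all products of two infinite groups. The two new dynamical results are that the uniform Rokhlin property always implies comparison, and that it holds for all free minimal actions of groups in this class.

## 1. Introduction

Throughout, $G$ is a countably infinite amenable group acting on a nonempty compact metrizable space $X$. The letter $\mu$ denotes an invariant Borel probability measure, and
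$$\|E\|=\sup_\mu \mu(E).$$
For closed $E$ this is the orbit capacity.

A nonempty finite set $S\subseteq G$ is *$(K,\varepsilon)$-invariant* if $|sS\,\triangle\, S|\le\varepsilon|S|$ for all $s\in K$. A set $U\subseteq X$ is *$S$-free* if the sets $gU$, $g\in S$, are pairwise disjoint. We use four standard properties of actions.

* **Small boundary property (SBP).** The open sets $U$ with $\|\partial U\|=0$ form a basis.
* **Uniform Rokhlin property (URP).** For every finite $K$ and $\varepsilon>0$, there are finitely many open sets $U_i$ and $(K,\varepsilon)$-invariant sets $S_i$ such that the sets $gU_i$ ($g\in S_i$) are pairwise disjoint and $\|X\setminus\bigcup_i S_iU_i\|<\varepsilon$.
* **Comparison.** If $A$ is closed, $B$ is open and $\mu(A)<\mu(B)$ for all $\mu$, then $A$ has a finite open cover whose members have pairwise disjoint translates inside $B$.
* **Marker property.** For every finite $F$, there is an $F$-free open set $U$ with $GU=X$. Every free minimal action has this property.

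### Previous results

Elliott and Niu [EN17] proved that $C(X)\rtimes\mathbb Z$ is $\mathcal Z$-stable for an infinite minimal system of mean dimension zero. They use the hypothesis through the SBP, which is equivalent to it for these systems [LW, Lin]. For general groups the equivalence is not known, so there are two extension problems. To my knowledge, the best results were as follows.

*Assuming the SBP.* Kerr and Szabó [KS] expected $\mathcal Z$-stability for all free minimal actions of amenable groups with the SBP. Naryshkin proved it for groups of polynomial growth [Na22] and for FC groups, that is, groups with finite conjugacy classes [Na24]. Glasner and Liu [GL] treated all amenable groups under the stronger *topological* small boundary property, which covers finite-dimensional spaces.

*Assuming mean dimension zero.* Niu proved $\mathcal Z$-stability for $\mathbb Z^d$ [Ni21, Ni24], and Naryshkin proved it for FC groups [Na24]. For groups with an infinite conjugacy class, Naryshkin asked, in an equivalent form, whether free minimal actions have the URP.

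*The converse.* The Phillips–Toms formula $\operatorname{rc}=\frac12\operatorname{mdim}$ was proved for $\mathbb Z$ by OpenAI [OAI]. Elliott and Niu [EN26] extended it to actions with the URP and Cuntz comparison of open sets. (Corollary 1.4 of [EN26] is printed without these hypotheses. Its main theorem and abstract assume them, and I read the corollary accordingly.)

### New results

**Theorem A.** *Let $G$ be any countably infinite amenable group. Every free action $G\curvearrowright X$ with the SBP is almost finite in the sense of [Ke]. If the action is also minimal, then $C(X)\rtimes G$ is $\mathcal Z$-stable.*

This confirms the expectation of Kerr and Szabó. It applies to every free minimal action with countably many ergodic measures, since then all but countably many spheres about any point are null for every $\mu$.

Let $\mathcal C$ be the class of countable amenable groups $G$ with the following property:

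> $G$ has an infinite subnormal subgroup $H$, each element of which centralizes some infinite subnormal subgroup of $G$.

An amenable group with a subnormal subgroup in $\mathcal C$ is itself in $\mathcal C$. The class contains the following countable amenable groups.

* Infinite FC groups, since each centralizer contains a normal subgroup of finite index.
* All infinite virtually solvable groups. Indeed, take a solvable normal subgroup of finite index. The last infinite term of its derived series has finite commutator subgroup, so is FC.
* All products $G_1\times G_2$ of infinite groups, with $H=G_1$.
* Wreath products $P\wr Q$ with $P\neq1$ and $Q$ infinite, and weakly branch groups such as the Grigorchuk and Basilica groups. Each has a normal subgroup that is a product of two infinite groups.

**Theorem B.** *Let $G\in\mathcal C$ act freely and minimally on $X$. The following are equivalent:*

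1. $\operatorname{mdim}(X,G)=0$;
2. *the action has the SBP;*
3. *the action is almost finite;*
4. *$C(X)\rtimes G$ is $\mathcal Z$-stable.*

*Whatever the mean dimension, $C(X)\rtimes G$ has stable rank one and radius of comparison $\frac12\operatorname{mdim}(X,G)$.*

The tensor product theorem of [EN17] extends with no further restriction on the groups.

**Corollary C.** *For free minimal actions $G_i\curvearrowright X_i$ ($i=1,2$) of arbitrary countably infinite amenable groups, $(C(X_1)\rtimes G_1)\otimes(C(X_2)\rtimes G_2)$ is $\mathcal Z$-stable.*

These results follow from two dynamical theorems, whose proofs are self-contained.

**Theorem D.** *For every countably infinite amenable group, the URP implies comparison.*

**Theorem E.** *If $G\in\mathcal C$, every free action of $G$ with the marker property has the URP.*

I do not prove Theorems B and E for all amenable groups.

### Method and credit

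Both proofs pass to a factor generated by finitely many functions with small supports. In that factor, the boundaries of finitely many open sets can be packed into those supports (Lemma 2.3).

For Theorem D we follow the plan of Glasner and Liu: cancel approximately, then absorb the remainder using $3a\le2b\Rightarrow a\le b$. We prove both steps in arbitrary dimension, with an additive error that does not accumulate. The use of sinkless orientations for halving is familiar from distributed algorithms [GS], and our use of an ordered free group is in the spirit of [Mi].

For Theorem E, the new step is the use of normal subgroups and centralizers to remove fixed points from such factors. The passage from there to the URP follows Naryshkin's strategy [Na24] of bounding the number of colours before applying an Ornstein–Weiss construction [OW].

## 2. Preliminaries

In this section $Y$ is a compact metrizable $G$-space, not necessarily free.

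**Lemma 2.1.**

(a) *If closed sets $C_n$ decrease to $C$, then $\|C_n\|\to\|C\|$. In particular, a closed set $C$ has open neighbourhoods of norm arbitrarily close to $\|C\|$.*

(b) *Let $h$ be bounded and lower semicontinuous, with $\int h\,d\mu>0$ for all $\mu$. There is $\delta>0$ such that $\sum_{g\in S}h(gy)\ge\delta|S|$ for all $y$ and all sufficiently invariant $S$.*

*Proof.* (a) If $\mu_n(C_n)\ge c$ for all $n$, then any limit point $\mu$ satisfies $\mu(C_m)\geq c$ for all $m$. Hence $\mu(C)\ge c$.

(b) By semicontinuity, $\mu\mapsto\int h\,d\mu$ has a positive minimum $2\delta$. If the assertion failed, a limit of empirical measures along a Følner sequence would be an invariant measure with $\int h\,d\mu\le\delta$. ∎

### Subequivalence

A *multiset* is a subset $A$ of $Y\times I$, with $I$ finite. The sets $Y\times\{i\}$ are called *sheets*. Let $n_A(y)$ be the number of points of $A$ above $y$, and put $\mu(A)=\int n_A\,d\mu$. The sum $A+A'$ is the disjoint union on separate sheets, and $kA$ is the sum of $k$ copies of $A$.

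A *move* is a map $(y,i)\mapsto(gy,j)$ from one sheet to another, with $g\in G$ fixed. For compact $A$, write $A\prec B$ if $A$ is a finite union of compact sets that are carried by moves to pairwise disjoint subsets of $B$. The following rules are immediate.

* Relations $\prec$ can be added, and can be pulled back along factor maps. Also $A\cup A'\prec A+A'$.
* If $A\prec B$ and every compact subset of $B$ is $\prec B'$, then $A\prec B'$.
* If $A\prec B$ and $B$ is open, then some compact neighbourhood of $A$ is $\prec B$.

By the last rule, the conclusion in the definition of comparison is exactly $A\prec B$.

The next lemma is a form of Naryshkin's greedy argument [Na22].

**Lemma 2.2.** *If $A$ is compact, $B$ is open and $n_A\le n_B$, then $A\prec B$.*

*Proof.* For a move $\gamma(y,i)=(y,j)$, put
$$A'=A\setminus\gamma^{-1}(B),\qquad B'=B\setminus\gamma\bigl(A\cap(Y\times\{i\})\bigr).$$
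Then $A'$ is compact, $B'$ is open, and $n_{A'}\le n_{B'}$.

If $A'\prec B'$, choose a compact neighbourhood $N$ of $A'$ with $N\prec B'$. The move $\gamma$ carries the compact set $A\setminus\operatorname{int}N$ into $B\setminus B'$, so $A\prec B$.

Apply this reduction successively for all pairs $(i,j)$. At the end, no point of $Y$ lies below both remaining multisets. The inequality then forces the compact one to be empty. ∎

### Factors and general position

Let $\varphi=(\varphi_1,\dots,\varphi_m)$ be a finite tuple of continuous functions $X\to[0,1]$. Define
$$\pi_\varphi(x)=(\varphi(gx))_{g\in G},\qquad Y_\varphi=\pi_\varphi(X)\subseteq([0,1]^m)^G.$$
With the shift action, $Y_\varphi$ is a factor of $X$, and we regard the $\varphi_i$ as functions on it. Invariant measures lift because $G$ is amenable, so taking preimages preserves $\|\cdot\|$. Define an open multiset and a *cost* by
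$$V_\varphi=\sum_{i}\{0<\varphi_i<1\},\qquad c(\varphi)=\sum_i\|\{0<\varphi_i<1\}\|.$$

**Lemma 2.3.** *Let $K_\alpha\subseteq U_\alpha$ be finitely many pairs of subsets of $Y_\varphi$, with $K_\alpha$ compact and $U_\alpha$ open. There are open sets $O_\alpha$ with $K_\alpha\subseteq O_\alpha\subseteq\overline{O_\alpha}\subseteq U_\alpha$ and*
$$\sum_\alpha\partial O_\alpha\prec V_\varphi .$$
*In particular, $\|\bigcup_\alpha\partial O_\alpha\|\le c(\varphi)$.*

*Proof.* Choose pairwise disjoint dense sets $Q_{\alpha,g}\subseteq(0,1)$, indexed by $\alpha$ and $g\in G$. For each fixed $\alpha$, the sets
$$\{y:\varphi_i(gy)<t\},\qquad \{y:\varphi_i(gy)>t\}\qquad(t\in Q_{\alpha,g})$$
form a subbasis of $Y_\varphi$. By compactness, we can take $O_\alpha$ to be a finite union of finite intersections of these sets.

Then $\partial O_\alpha$ is covered by finitely many compact sets $\{y:\varphi_i(gy)=t\}$ with $t\in Q_{\alpha,g}$. Move each such set by $g$ onto the level set $\{\varphi_i=t\}$ in the $i$th sheet of $V_\varphi$. The images are disjoint, because $t$ determines $\alpha$ and $g$. ∎

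## 3. A matching result

Let $Y$ be any compact metrizable $G$-space. Let $A\subseteq Y\times I$ be compact and $B\subseteq Y\times J$ open. Put $E=A\times\{1,\dots,k\}$.

A *$k$-port system* from $A$ to $B$ is a map $p:E\to B$ such that:

* $p((y,i),r)=(gy,j)$, where $g\in G$ and $j\in J$ are given locally constant functions on $E$;
* every fibre of $p$ has at most two points.

**Proposition 3.1.** *Suppose there is a $k$-port system from $A$ to $B$.*

(a) *If $k=3$, then $A\prec B$.*

(b) *If $k=2$, then for every $L\ge 1$ there are compact sets $A',R$ with $A=A'\cup R$, $A'\prec B$ and $LR\prec B$.*

The rest of this section is the proof.

Call the points of $A$ *vertices* and those of $E$ *half-edges*. Let $v:E\to A$ be the projection, which is an open map. The *label* of $h=((y,i),r)$ is
$$\lambda(h)=(i,r,g(h),j(h)).$$
It is locally constant and takes values in a finite set $\Lambda$.

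Two distinct half-edges are *partners* if they have the same image under $p$. Each half-edge $h$ has at most one partner, denoted $h^*$. Partners have different labels, since $p(h)$ and $\lambda(h)$ determine $h$. Consequently the set of pairs of partners is compact.

A *selection* is a compact set $C\subseteq E$ containing no pair of partners. Splitting $C$ according to labels shows that $v(C)\prec B$. By compactness, every selection has a neighbourhood that is a selection.

### Step 1. Reduction to the core

Put $A_0=A$. Given $A_n$, let $E_n=v^{-1}(A_n)$, and let $A_{n+1}$ consist of the vertices in $A_n$ all of whose half-edges have partners in $E_n$. These sets are compact. Put $A_\infty=\bigcap_n A_n$ and $E_\infty=v^{-1}(A_\infty)$.

**Claim.** *Let $O\subseteq A$ be relatively open. If $A_\infty\subseteq O\cup v(C)$ for a selection $C$, then $A=O\cup v(\widetilde C)$ for some selection $\widetilde C$.*

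Enlarge $C$ to a neighbourhood that is still a selection. Then $O\cup v(C)$ is a neighbourhood of $A_\infty$, so it contains some $A_n$. We may replace $C$ by $C\cap E_n$.

We now induct downwards. Suppose $C\subseteq E_{n+1}$ is a selection with $A_{n+1}\subseteq O\cup v(C)$. Let $C'$ be a selection that is a neighbourhood of $C$ in $E_n$. The set
$$K=A_n\setminus\bigl(O\cup v(\operatorname{int}_{E_n}C')\bigr)$$
is compact and misses $A_{n+1}$. Thus each vertex of $K$ has a half-edge with no partner in $E_n$. Such half-edges form an open subset of $E_n$, so some compact set $C''$ of them satisfies $K\subseteq v(C'')$.

Then $C'\cup C''\subseteq E_n$ is a selection, and $A_n\subseteq O\cup v(C'\cup C'')$. This proves the claim.

### Step 2. Walks in the core

On $E_\infty$, the map $h\mapsto h^*$ is an everywhere defined involution without fixed points. It is continuous because its graph is compact. Thus $A_\infty$ is a $k$-regular multigraph with edges $\{h,h^*\}$.

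A *walk* of length $l\geq1$ is a sequence $h_0,\dots,h_{l-1}$ in $E_\infty$ with
$$v(h_{t+1})=v(h_t^*),\qquad h_{t+1}\ne h_t^*.$$
It runs from $v(h_0)$ to $v(h_{l-1}^*)$. Its reverse is $h_{l-1}^*,\dots,h_0^*$. Continuity of the involution gives the following principle.

> **Locality.** A function of $a\in A_\infty$ that depends only on the labels along walks of bounded length from $a$ is locally constant.

The *displacement* $d(h)=g(h^*)^{-1}g(h)$ carries the $Y$-coordinate of $v(h)$ to that of $v(h^*)$. Only finitely many displacements occur.

Let $\mathbb F$ be the free group on $\Lambda$. Free groups are bi-orderable; fix a bi-invariant total order on $\mathbb F$. Put
$$w(h)=\lambda(h)\lambda(h^*)^{-1}.$$
The *word* of a walk is $w(h_0)\cdots w(h_{l-1})$. This word is reduced, because partners have different labels and so do distinct half-edges at one vertex. It is therefore nontrivial.

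Call a walk *positive* if its word is greater than $1$. Reversal inverts the word, so exactly one of a walk and its reverse is positive.

### Step 3. Proof of (a)

By Step 1 with $O=\varnothing$, it suffices to find a selection covering $A_\infty$. Choose a finite set $F\subseteq G$ such that
$$|F\cap d^{-1}F|>\tfrac23|F|$$
for every displacement $d$, and put $\ell=|F||I|$.

A *cycle* is a walk $h_0,\dots,h_{l-1}$ that ends in its initial sheet and satisfies
$$d(h_{l-1})\cdots d(h_0)=e,\qquad h_0\ne h_{l-1}^*.$$
Such a walk ends at its initial vertex. Rotations and reverses of cycles are cycles, and being a cycle depends only on the labels.

Let $Z_1$ be the set of vertices on cycles of length at most $\ell$, and let $Z_0=A_\infty\setminus Z_1$. Both are clopen in $A_\infty$ by locality.

*Vertices in $Z_1$.* For each positive cycle $h_0,\dots,h_{l-1}$ with $l\le\ell$, put $w_t=w(h_0)\cdots w(h_{t-1})$, with $w_0=1$. For $0\le t<l$, offer the value
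$$(w_t,-t)\in\mathbb F\times\mathbb Z$$
to the vertex $v(h_t)$. Let $u(a)$ be the least value offered to $a\in Z_1$, in the lexicographic order. There are only finitely many possible values, and $u$ is locally constant.

Let $\mathbb F$ act on $\mathbb F\times\mathbb Z$ by right multiplication in the first coordinate. This preserves the order. Select a half-edge $h$ if both $v(h)$ and $v(h^*)$ lie in $Z_1$ and
$$u(v(h))\,w(h)>u(v(h^*)).$$
Since $w(h^*)=w(h)^{-1}$, no two partners are selected.

Every $a\in Z_1$ has a selected half-edge. Indeed, suppose its least offer is $(w_t,-t)$, with $a=v(h_t)$. If $t<l-1$, then
$$u(a)w(h_t)=(w_{t+1},-t)>(w_{t+1},-t-1)\ge u(v(h_t^*)).$$
If $t=l-1$, then positivity gives
$$u(a)w(h_t)=(w_l,-t)>(1,0)\ge u(v(h_t^*)).$$

*Vertices in $Z_0$.* For $y\in Y$, define a finite multigraph $\Gamma_y$. Its vertices are the pairs $(f,i)\in F\times I$ with $(fy,i)\in Z_0$. Each vertex has three slots $(f,i,r)$, corresponding to the half-edges $h=((fy,i),r)$. If
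$$h^*=((d(h)fy,i'),r')$$
and $(d(h)f,i')$ is a vertex of $\Gamma_y$, join the slots $(f,i,r)$ and $(d(h)f,i',r')$ by an edge.

A circuit in $\Gamma_y$, including a loop or a double edge, would give a cycle of length at most $\ell$ in $Z_0$. So $\Gamma_y$ is a forest.

Fix a linear order on $F\times I$, and root each component at its least vertex. At every other vertex, mark the slot leading towards the root. Each vertex has at most one marked slot, and each edge has exactly one marked end.

For a half-edge $h=((y,i),r)$ at a vertex of $Z_0$, put
$$q(h)=\frac1{|F|}\bigl|\{f\in F:(f,i,r)\text{ is marked in }\Gamma_{f^{-1}y}\}\bigr|.$$
The marking of a slot depends only on its component, so $q$ is locally constant. The three values of $q$ at a vertex sum to at most $1$.

Suppose $v(h)$ and $v(h^*)$ both lie in $Z_0$. For each $f\in F\cap d(h)^{-1}F$, the term for $f$ in $q(h)$ and the term for $d(h)f$ in $q(h^*)$ refer to the two ends of one edge of $\Gamma_{f^{-1}y}$. Hence
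$$q(h)+q(h^*)>\tfrac23.$$

Select those half-edges $h$ at vertices of $Z_0$ for which $q(h)\le\frac13$. Every vertex of $Z_0$ has one, and no two are partners. They do not conflict with the half-edges selected earlier, since those belong to edges with both ends in $Z_1$.

The selected set is clopen in $E_\infty$, so it is a selection covering $A_\infty$. This proves (a).

### Step 4. Proof of (b)

An *orientation* is a clopen subset of $E_\infty$ containing exactly one end of each edge. For example, $\{h:w(h)>1\}$ is an orientation. A *sink* is a vertex with no half-edge in the orientation. A *segment* is a walk from a sink to a sink, possibly the same one, with no sink in between.

The graph is $2$-regular, so each half-edge occurs in at most one segment. Thus each edge occurs in at most one positive segment, and in only one direction.

Modify the orientation by directing every positive segment of length at most $2L$ forwards. That is, select its half-edges $h_t$ in place of their partners. The result is an orientation by locality. No new sink appears, and every segment of length at most $2L$ loses a sink at one of its ends.

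Each new segment is therefore either an old segment of length greater than $2L$, or a concatenation of at least two old segments. A lower bound $s$ on segment lengths improves to $\min(2s,2L+1)$. After finitely many repetitions, we obtain an orientation $C$ with no walk of length at most $2L$ between sinks.

Let $R_\infty$ be its compact set of sinks. For $a\in R_\infty$, let $h_0(a),\dots,h_{L-1}(a)$ be the walk starting with the half-edge $(a,1)$. We claim that the points
$$p(h_t(a))\qquad(a\in R_\infty,\ 0\le t<L)$$
are distinct. A coincidence could arise in two ways.

* If $h_t(a)=h_{t'}(a')$ with $t\ge t'$, then tracing backwards gives $h_{t-t'}(a)=h_0(a')$. There are no short walks between sinks, so $t=t'$ and $a=a'$.
* If $h_t(a)=h_{t'}(a')^*$, there is a walk of length $t+t'+1<2L$ from $a$ to $a'$, which is impossible.

Each map $a\mapsto p(h_t(a))$ agrees locally with a move. Hence $LR_\infty\prec B$.

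Choose a compact neighbourhood $R$ of $R_\infty$ in $A$ with $LR\prec B$. Step 1, applied with $O=\operatorname{int}_A R$, gives a selection $\widetilde C$ with $A=R\cup v(\widetilde C)$. Take $A'=v(\widetilde C)$. ∎

## 4. The uniform Rokhlin property implies comparison

Fix a tuple $\varphi$, and write $Y=Y_\varphi$ and $V=V_\varphi$. In the next lemma only one copy of $V$ is lost, however many sheets $A$ has.

**Lemma 4.1.** *Let $A$ be a compact multiset and $B$ an open multiset over $Y$.*

(a) *If $3A\prec2B$, then $A\prec B+V$.*

(b) *If $2A\prec2B$, then for every $L\geq1$ there are compact sets $A',R$ with $A=A'\cup R$, $A'\prec B+V$ and $LR\prec B$.*

*Proof.* Suppose $kA\prec2B$, where $k\in\{2,3\}$ and $A\subseteq Y\times I$. Write the pieces as $K_\alpha\times\{(i_\alpha,r_\alpha)\}$, with $i_\alpha\in I$ and $1\le r_\alpha\le k$, and let $\gamma_\alpha$ be the moves.

By Lemma 2.3, enlarge the $K_\alpha$ to open sets $O_\alpha$ whose images are still pairwise disjoint in $2B$, and for which $\sum_\alpha\partial O_\alpha\prec V$. The compact multiset $\bigcup_\alpha\partial O_\alpha\times\{i_\alpha\}$ then has an open neighbourhood $N\subseteq Y\times I$ with $\overline N\prec V$.

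Each set $O_\alpha\times\{i_\alpha\}$ meets $A\setminus N$ in a relatively clopen set. For $(y,i)\in A\setminus N$ and $r\le k$, take the first $\alpha$ such that $(i_\alpha,r_\alpha)=(i,r)$ and $y\in O_\alpha$. Apply $\gamma_\alpha$, followed by the map $2B\to B$ that identifies the two copies.

This defines a $k$-port system from $A\setminus N$ to $B$. Apply Proposition 3.1 to it, and send $A\cap\overline N$ into $V$. ∎

**Proposition 4.2.** *Let $A\subseteq Y$ be closed, and let $B$ be an open multiset with $\mu(A)<\mu(B)$ for all $\mu$. Then*
$$A\prec2B+5V.$$

*Proof.* We first amplify, then halve repeatedly, and finally absorb the remainder.

*Amplification.* The function $h=n_B-1_A$ is lower semicontinuous, integer valued and at least $-1$. Lemma 2.1 gives a finite $F$ with $\sum_{g\in F}h(gy)\ge1$ for all $y$.

Choose $n\geq1$ with $2^n\ge|F|^2$, and write $2^n=q|F|+r$ with $0\le r<|F|\le q$. List $F$ exactly $q$ times and add $r$ copies of $e$. The resulting elements $g_1,\dots,g_{2^n}$ satisfy $\sum_t h(g_ty)\ge0$. Lemma 2.2 gives $\sum_t g_t^{-1}A\prec\sum_t g_t^{-1}B$, and therefore
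$$2^nA\prec2^nB.$$

*Halving.* Put $L=3^n$ and $A_n=A$. We construct closed sets $A_k\subseteq Y$ by downward induction, with
$$2^kA_k\prec2^kB+2V. \tag{1}$$
For $k\ge1$, the right side is $2(2^{k-1}B+V)$. Lemma 4.1(b) gives $2^{k-1}A_k=A'\cup R'$, where
$$A'\prec2^{k-1}B+2V,\qquad LR'\prec2^{k-1}B+V.$$
Let $A_{k-1}$ be the set of points of $A_k$ all of whose copies lie in $A'$. Let $R_k$ be the projection of $R'$ to $Y$. Both sets are closed, and (1) holds for $k-1$. Moreover,
$$A_k=A_{k-1}\cup R_k,\qquad LR_k\prec2^{k-1}B+V.$$
With $R=R_1\cup\dots\cup R_n$, we obtain
$$A=A_0\cup R,\qquad A_0\prec B+2V,\qquad 3^nR\prec2^n(B+V).$$

*Absorption.* For $k\ge 1$, Lemma 4.1(a) gives
$$3^kR\prec2^k(B+V)+2V\quad\Longrightarrow\quad3^{k-1}R\prec2^{k-1}(B+V)+2V.$$
After $n$ applications, $R\prec B+3V$. Hence $A\prec2B+5V$. ∎

**Proof of Theorem D.** Let $A\subseteq X$ be closed and $B\subseteq X$ open, with $\mu(A)<\mu(B)$ for all $\mu$. Lemma 2.1 gives $0<\delta<1$ such that every sufficiently invariant $S$ satisfies
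$$|\{g\in S:gx\in A\}|+\delta|S|\le|\{g\in S:gx\in B\}|\qquad(x\in X). \tag{2}$$

Put $\varepsilon=\delta/5$. Since $G$ is infinite, sufficiently invariant sets are large. The URP therefore gives disjoint open towers $(S_i,U_i)$ such that each $S_i$ satisfies (2), $|S_i|\ge7/\varepsilon$, and the remainder
$$R=X\setminus\bigcup_iS_iU_i$$
has $\|R\|<\varepsilon$.

Choose $\varphi_i$ with $\{\varphi_i>0\}=U_i$. Then the $U_i$ are preimages of open subsets of $Y_\varphi$, and $R$ is the preimage of a closed subset. With $k_i=\lceil2\varepsilon|S_i|\rceil$, every $\mu$ satisfies
$$\sum_ik_i\mu(U_i)\ge2\varepsilon(1-\varepsilon)>\varepsilon>\mu(R).$$
Apply Proposition 4.2 in $Y_\varphi$ and pull back to $X$. This gives
$$R\prec\sum_im_iU_i,\qquad m_i=2k_i+5\le4\varepsilon|S_i|+7\le\delta|S_i|.$$

Choose a compact neighbourhood $N$ of $R$ with $N\prec\sum_i m_iU_i$. Then choose compact sets $K_i\subseteq U_i$ so large that $N\prec\sum_i m_iK_i$ and $X\setminus\operatorname{int}N\subseteq\bigcup_i S_iK_i$. We get
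$$A\prec\sum_i\Bigl(m_iK_i+\sum_{g\in S_i}(K_i\cap g^{-1}A)\Bigr)\prec\sum_i\sum_{g\in S_i}(U_i\cap g^{-1}B),$$
where the second relation follows from (2) and Lemma 2.2. The sets $g(U_i\cap g^{-1}B)$ are pairwise disjoint subsets of $B$. Thus $A\prec B$. ∎

## 5. Establishing the uniform Rokhlin property

In this section the action on $X$ is free. For a tuple $\varphi$, define the closed set
$$\operatorname{Fix}_\varphi(s)=\{x\in X:\pi_\varphi(sx)=\pi_\varphi(x)\}.$$
It satisfies $\operatorname{Fix}_\varphi(gsg^{-1})=g\operatorname{Fix}_\varphi(s)$. Concatenating tuples adds their costs and intersects their fixed sets. We make three definitions.

* The tuple $\varphi$ *detects* $s$ if $\operatorname{Fix}_\varphi(s)=\varnothing$.
* An element $s\neq e$ is *cheap* if it is detected by tuples of arbitrarily small cost.
* A subgroup $H\le G$ is *sweeping* if there are open sets $U\subseteq X$ of arbitrarily small norm with $HU=X$.

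Norms always refer to $G$-invariant measures. The marker property implies that $G$ is sweeping, since an $F$-free set has norm at most $1/|F|$.

### 5.1. Cheap elements and sweeping subgroups

**Lemma 5.1.** *For each $s\ne e$, there is a number $N(s)$ with the following property. For every open $U\subseteq X$, there is a tuple $\psi$ with*
$$c(\psi)\le N(s)\|U\|,\qquad \operatorname{Fix}_\psi(s)\cap U=\varnothing .$$
*Consequently, $s$ is cheap if either of the following holds:*

(a) *$s$ centralizes a sweeping subgroup;*

(b) *for every $\delta>0$, there is $\varphi$ with $c(\varphi)<\delta$ and $\|\operatorname{Fix}_\varphi(s)\|<\delta$.*

*Proof.* By freeness and compactness, cover $X$ by open sets $O_1,\dots,O_{N(s)}$ with $sO_j\cap O_j=\varnothing$. Choose $\psi_j$ with $\{\psi_j>0\}=U\cap O_j$. If $x\in U\cap O_j$, then $\psi_j(x)>0=\psi_j(sx)$. This proves the first assertion.

In case (a), let $H$ be the subgroup, and take $U$ of small norm with $HU=X$. The set $\operatorname{Fix}_\psi(s)$ is $H$-invariant and misses $U$, so it is empty.

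In case (b), take an open $U\supseteq\operatorname{Fix}_\varphi(s)$ with $\|U\|<\delta$. The concatenation $(\varphi,\psi)$ detects $s$ and costs less than $(1+N(s))\delta$. ∎

**Lemma 5.2.** *Let $H\le G$, and suppose every $H$-orbit in $Y_\varphi$ has at least $k$ points. Then there is an open $U\subseteq Y_\varphi$ with*
$$HU=Y_\varphi,\qquad \|U\|<2/k+c(\varphi).$$

*Proof.* Each point has a neighbourhood that is $F$-free for some $k$-element set $F\subseteq H$. By compactness and Lemma 2.3, there is an open cover $O_1,\dots,O_m$ such that each $O_j$ is $F_j$-free for such a set $F_j$, and $\|\bigcup_j\partial O_j\|\le c(\varphi)$. Put
$$W_j=H(O_1\cup\dots\cup O_{j-1}),\qquad Z=\bigcup_j(\overline{O_j}\setminus W_j).$$
The set $Z$ is closed. It meets every $H$-orbit, as one sees by taking the first $O_j$ that meets the orbit.

The sets $f(O_j\setminus W_j)$, for $f\in F_j$ and $j\le m$, are pairwise disjoint. Hence $\sum_j\mu(O_j\setminus W_j)\le1/k$ for all $\mu$, and so $\|Z\|\le1/k+c(\varphi)$. Take a small open neighbourhood of $Z$. ∎

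**Lemma 5.3.** *An infinite normal subgroup $H'$ of a sweeping subgroup $H$ is sweeping.*

*Proof.* Fix $k$ and a $k$-element set $F\subseteq H'$. Let $N$ be the sum of the numbers $N(s)$ over $s\in F^{-1}F\setminus\{e\}$. Choose an open $U$ with $HU=X$ and $N\|U\|<1/k$.

Lemma 5.1 gives a tuple $\varphi$ of cost less than $1/k$ such that, for every $z\in U$, the points $f\pi_\varphi(z)$, $f\in F$, are distinct. Given $x\in X$, choose $h\in H$ with $hx\in U$. The $k$ points
$$h^{-1}fh\,\pi_\varphi(x)\qquad(f\in F)$$
are distinct. By normality, they lie in the $H'$-orbit of $\pi_\varphi(x)$.

Lemma 5.2 now gives an open set of norm less than $3/k$ that meets every $H'$-orbit. Pull it back to $X$. ∎

**Lemma 5.4.** *Let $H\le G$ be infinite, and suppose all its nontrivial elements are cheap. Then every $s\ne e$ that normalizes $H$ is cheap.*

*Proof.* Any finite subset of $H\setminus\{e\}$ is detected by a single tuple of arbitrarily small cost. By Lemma 5.2, every infinite subgroup of $H$ is therefore sweeping. If the centralizer of $s$ in $H$ is infinite, Lemma 5.1(a) applies.

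Otherwise, for every $k$ there are distinct $H$-conjugates $s_1,\dots,s_k$ of $s$. They all lie in $sH$, so $s_i^{-1}s_j\in H\setminus\{e\}$ for $i\ne j$. Choose a tuple $\varphi$ of cost less than $1/k$ that detects all these elements.

The sets $\operatorname{Fix}_\varphi(s_i)$ are then pairwise disjoint translates of $\operatorname{Fix}_\varphi(s)$. Thus $\|\operatorname{Fix}_\varphi(s)\|\le1/k$, and Lemma 5.1(b) applies. ∎

### 5.2. From cheap elements to towers

**Lemma 5.5.** *Suppose every nontrivial element of $G$ is cheap, and let $s\ne e$. Let $n(s)$ be the order of $s$ if this is finite, and $3$ otherwise. For every $\delta>0$, there are a tuple $\varphi$ with $c(\varphi)<\delta$ and $n(s)$ open sets $P_j\subseteq Y_\varphi$ such that*
$$sP_j\cap P_j=\varnothing,\qquad \Bigl\|Y_\varphi\setminus\bigcup_jP_j\Bigr\|<\delta.$$

*Proof.* *Finite order.* Let $s$ have order $q$. Choose $\varphi$ detecting $s,\dots,s^{q-1}$, with $c(\varphi)<\delta/q$. By Lemma 2.3, cover $Y_\varphi$ by $\langle s\rangle$-free open sets $O_1,\dots,O_m$ such that $\Theta=\bigcup_j\partial O_j$ has norm at most $c(\varphi)$. The set
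$$D=\bigcup_j\Bigl(O_j\setminus\langle s\rangle\bigcup_{i<j}O_i\Bigr)$$
meets each $\langle s\rangle$-orbit exactly once, and $\partial D\subseteq\langle s\rangle\Theta$. The $q$ translates of $\operatorname{int}D$ by powers of $s$ have the required properties.

*Infinite order.* Detect sufficiently many powers of $s$ at small cost, and apply Lemma 5.2. This gives $\varphi$ with $c(\varphi)<\delta$ and an open $U\subseteq Y_\varphi$ with $\|U\|<\delta$ and $\langle s\rangle U=Y_\varphi$.

By compactness, there are a compact $K\subseteq U$ and an integer $m$ with $Y_\varphi=\bigcup_{t=0}^m s^{-t}K$. Choose a continuous $\rho:Y_\varphi\to[0,1]$ equal to $1$ on $K$, with closed support in $U$. Following Lindenstrauss [Lin], set
$$f(y)=\sum_{t\ge0}\ \prod_{r=0}^t\bigl(1-\rho(s^ry)\bigr).$$
The terms with $t\ge m$ vanish, so $f$ is continuous. Outside $\operatorname{supp}\rho$, we have $f(y)=f(sy)+1$. The three sets
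$$P_j=\Bigl\{y\notin\operatorname{supp}\rho:\operatorname{dist}\bigl(f(y),\tfrac{2j}3+2\mathbb Z\bigr)<\tfrac12\Bigr\}\qquad(j=0,1,2)$$
cover the complement of $\operatorname{supp}\rho$ and satisfy $sP_j\cap P_j=\varnothing$. ∎

**Proposition 5.6.** *If every nontrivial element of $G$ is cheap, then the action has the URP.*

*Proof.* Fix a nonempty finite $K\subseteq G$ and $0<\varepsilon<1$. Put
$$\eta=\varepsilon/4,\qquad \theta=\frac{\varepsilon\eta^2}{2|K|}.$$
Choose a $(K,\theta)$-invariant set $T$, and let $n=\prod_{s\in T^{-1}T\setminus\{e\}}n(s)$.

Apply Lemma 5.5 to each $s\in T^{-1}T\setminus\{e\}$. Concatenate the tuples, and form all intersections of one open set for each $s$. This gives $n$ open $T$-free subsets of a factor $Y=Y_\varphi$. The cost of $\varphi$ and the norm of the uncovered set can be made arbitrarily small, while $n$ stays fixed.

Shrink these sets using Lemmas 2.1(a) and 2.3. We obtain $T$-free open sets $P_1,\dots,P_n$ such that, with $\Theta=\bigcup_j\partial P_j$,
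$$\Bigl\|Y\setminus\bigcup_jP_j\Bigr\|<\eta,\qquad |T|^{2n+1}\|\Theta\|<\eta. \tag{3}$$

*Construction.* Put $W_0=\varnothing$, and define successively
$$S_j(y)=\{t\in T:ty\notin W_{j-1}\},$$
$$C_j=\{y\in P_j:|S_j(y)|\ge\eta|T|\},\qquad W_j=W_{j-1}\cup TC_j.$$
Let $C_{j,S}=\{y\in C_j:S_j(y)=S\}$. Since each $P_j$ is $T$-free, the sets $tC_{j,S}$ with $t\in S$ partition $W_n$. In particular, with $C=\bigcup_j C_j$, every $\mu$ satisfies
$$\mu(C)\le\frac1{\eta|T|}. \tag{4}$$

*Coverage.* If $y\in\bigcup_j P_j$, then fewer than $\eta|T|$ elements $t\in T$ have $ty\notin W_n$. Integrating and using (3) gives $\mu(Y\setminus W_n)\le2\eta$.

*Invariance.* Let $s\in K$, $y\in C_{j,S}$ and $t\in S$, and suppose $st\notin S$. We claim that
$$ty\in(T\,\triangle\, s^{-1}T)C.$$
This is clear if $st\notin T$. Otherwise $sty\in W_{j-1}$, so $sty=t'y'$ for some $t'\in T$ and $y'\in C_i$ with $i<j$. Since $ty=s^{-1}t'y'$ is not in $W_{j-1}$, we have $s^{-1}t'\notin T$. This proves the claim.

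By (4) and the disjointness of the levels,
$$\sum_{j,S}|sS\,\triangle\, S|\,\mu(C_{j,S})\le2|T\,\triangle\, s^{-1}T|\,\mu(C)\le\frac{2\theta}\eta .$$
Hence the towers whose shapes are not $(K,\varepsilon)$-invariant have total measure at most $2|K|\theta/(\varepsilon\eta)=\eta$. Discard them.

*Openness.* By induction, each $C_{j,S}$ is a finite Boolean combination of sets $gP_i$ with $g\in(T^{-1}T)^n$. Replacing every base by its interior therefore loses only points of $T(T^{-1}T)^n\Theta$. By (3), this set has norm less than $\eta$.

The remaining open towers leave a remainder of norm less than $4\eta=\varepsilon$. Pull them back to $X$. ∎

**Proof of Theorem E.** By the marker property, $G$ is sweeping. By Lemma 5.3, so is every infinite subnormal subgroup of $G$.

Let $H=H_0\lhd H_1\lhd\dots\lhd H_r=G$, with $H$ as in the definition of $\mathcal C$. By Lemma 5.1(a), all nontrivial elements of $H_0$ are cheap. Lemma 5.4 gives the same conclusion successively for $H_1,\dots,H_r$. Now apply Proposition 5.6. ∎

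## 6. The C\*-algebraic consequences

We use the following known results about free actions of countably infinite amenable groups on compact metrizable spaces.

* **(K1)** The SBP is equivalent to almost finiteness in measure, and so implies the URP [KS, Theorem 3.13]. Almost finiteness is equivalent to the SBP together with comparison [KS, Theorem 6.1].
* **(K2)** A minimal almost finite action has a $\mathcal Z$-stable crossed product [Ke, Theorem 12.4].
* **(K3)** The URP and mean dimension zero imply the SBP. For a minimal action with the URP and comparison, the crossed product has stable rank one and $\operatorname{rc}\le\frac12\operatorname{mdim}$. These are results of Niu and Li–Niu [Ni21, Ni22, LN], stated in this form in [Na24, Theorem 1.3].
* **(K4)** For a minimal action with the URP, $\operatorname{rc}(C(X)\rtimes G)\ge\frac12\operatorname{mdim}(X,G)$ [EN26, Theorem 1.2].

**Proof of Theorem A.** By (K1), the action has the URP. By Theorem D, it has comparison. It is therefore almost finite by (K1). In the minimal case, (K2) gives $\mathcal Z$-stability. ∎

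**Proof of Theorem B.** Theorems E and D give the URP and comparison. The implication 1⇒2 follows from (K3), the implication 2⇒3 from Theorem A, and 3⇒4 from (K2). Stable rank one and the formula for the radius of comparison follow from (K3) and (K4).

Finally, if the simple nuclear algebra $C(X)\rtimes G$ is $\mathcal Z$-stable, then it has strict comparison [Rø]. Its radius of comparison is then zero, which gives 4⇒1. ∎

Only the lower bound on the radius of comparison and the implication 4⇒1 depend on (K4).

**Proof of Corollary C.** The tensor product is the crossed product of the product action of $G_1\times G_2\in\mathcal C$ on $X_1\times X_2$. This action is free and minimal.

It has mean dimension zero by the calculation in [EN17], which we recall. Every finite open cover is refined by a product cover $\alpha_1\times\alpha_2$. For finite sets $F_i\subseteq G_i$, the join of this cover over $F_1\times F_2$ is the product of the joins of the $\alpha_i$ over the $F_i$. Writing $\mathcal D$ for the least order of an open refinement, this join therefore has a refinement of order at most
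$$|F_1|\,\mathcal D(\alpha_1)+|F_2|\,\mathcal D(\alpha_2).$$
After division by $|F_1||F_2|$, this tends to zero along Følner sequences. Theorem B now applies. ∎
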